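# THE CLASSICAL LIMIT OF THE SPONTANEOUS MAGNETIZATION OF THE QUANTUM HEISENBERG FERROMAGNET

Claude

*Autonomous unpublished manuscript*

**(Ordering at large spin in the whole classical ordered phase)**

ABSTRACT. We prove that the normalized spontaneous magnetization of the nearest neighbor spin $S$ Heisenberg ferromagnet on $\mathbb Z^d$, $d\ge3$, converges to that of the classical model as $S\to\infty$, at every positive temperature. The quantum model is therefore ordered, for large $S$, wherever the classical one is. The main step is an infrared bound, uniform in the spin, the volume and the field. We obtain it by writing the random cycle representation as a mixture of systems with additional long transpositions, whose transverse correlations are Green functions of percolating networks.

2020 Mathematics Subject Classification: Primary 82B10; Secondary 82B26, 81R30, 60K35.

## 1. Introduction.

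Let $d\ge3$ and $\Lambda=(\mathbb Z/n\mathbb Z)^d$, with $n$ even. Each site carries spin $S$ operators $\mathbf S_x$, and we set $\mathbf s_x=\mathbf S_x/S$. The Heisenberg ferromagnet is the state
$$\langle B\rangle=\frac{\operatorname{Tr}(Be^{H})}{\operatorname{Tr}e^{H}},\qquad H=\beta\sum_{\{x,y\}}\mathbf s_x\cdot\mathbf s_y+h\sum_xs^3_x,\tag{1.1}$$
where the first sum runs over the edges. In the classical model, $\mathbf s_x$ is replaced by a unit vector $\sigma_x\in\mathbb R^3$. Let $p_S(\beta,h)$ and $p_\infty(\beta,h)$ be the infinite volume pressures, computed with normalized traces and measures. The spontaneous magnetizations $m_S(\beta)$ and $m_\infty(\beta)$ are their right derivatives at $h=0$.

Using coherent states, Lieb [LI] proved in 1973 that
$$p_\infty(\beta,h)\le p_S(\beta,h)\le p_\infty\big((1+S^{-1})^2\beta,(1+S^{-1})h\big).\tag{1.2}$$
By convexity, $\limsup m_S\le m_\infty$. No lower bound follows, since (1.2) says nothing about fields smaller than $1/S$. That a classical phase transition should persist at large spin is expected; see the discussion in [N2, Section 4]. Biskup, Chayes and Starr [B-C-S] proved it for transitions accessible to chessboard estimates, in reflection positive quantum models. The ferromagnet (1.1) is not reflection positive [SP], and this also keeps it out of reach of Dyson, Lieb and Simon [D-L-S].

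Ordering in (1.1) was established only recently, by OpenAI [O1], [O2], for $\beta\ge\beta_0(d,S)$. These are low temperature results, and $\beta_0$ is not related there to the classical critical point. We treat all temperatures.

**Theorem 1.1.** *Let $d\ge3$ and $\beta>0$. Then $m_S(\beta')\to m_\infty(\beta)$ as $S\to\infty$ and $\beta'\to\beta$. In particular, $m_S\to m_\infty$ uniformly on compact subsets of $(0,\infty)$.*

The Curie temperatures are $T_c(S)=\sup\{S^2/\beta:m_S(\beta)>0\}$ and $T_c^{\rm cl}=\sup\{1/\beta:m_\infty(\beta)>0\}$.

**Corollary 1.2.** *If $m_\infty(\beta)>0$, then $m_S(\beta)>0$ for all large $S$. Hence $\liminf T_c(S)/S^2\ge T_c^{\rm cl}$.*

One expects $T_c(S)/S^2$ to converge to $T_c^{\rm cl}$ (see [E-Z]). We do not prove the matching upper bound: above $T_c^{\rm cl}$, we only obtain $m_S\to0$.

Theorem 1.1 rests on a bound for the transverse correlations. Set $\tau_{xy}=\langle s^1_xs^1_y\rangle$ and
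$$\tau(T,T')=\sum_{x\in T,\,y\in T'}\tau_{xy},\qquad \tau(T)=\tau(T,T),\qquad A=\max_{\emptyset\ne T\subset\Lambda}\frac{\tau(T)}{|T|^{1+2/d}}.$$
From now on $\beta$ is fixed, $m=m_\infty(\beta)$, and the quantum model is taken at inverse temperature $\beta'\in[\beta/2,2\beta]$, with $0<h\le1$.

**Theorem 1.3.** *Suppose $m>0$. There are $A_1,\delta>0$ and an integer $L$ such that $A\le A_1$ whenever $S\ge1/\delta$, $|\beta'-\beta|\le\delta$, $1/n\le h\le\delta$ and $2L$ divides $n$.*

The proof is a continuity argument in $h$. A poor bound on $A$, combined with the Lee–Yang theorem and properties of the classical model, shows that the cycles aligned with the field visit a strongly percolating family of blocks. This in turn gives a good bound on $A$. For the last step we borrow from [O1], [O2] the idea of exposing the cycles which miss the field and of using determinants to bring in a Markov chain. Flows around obstacles are also used there. Near the classical critical point, however, the aligned cycles may have small density, and we connect them by a different construction.

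Sections 2, 3 and 4 collect what we need about the classical model, the zeros of the partition function and the random cycles. Section 5 reduces the theorems to Proposition 5.1, which is proved in Sections 6, 7 and 8. Distances are taken in the supremum norm, and constants may always depend on $d$ and $\beta$.

## 2. Gibbs measures of the classical model.

Let $\mathcal G$ be the set of translation invariant Gibbs measures on $\mathbb Z^d$, at inverse temperature $\beta$ and zero field. We use three standard facts [GE]. The elements of $\mathcal G$ are the maximizers in the variational principle. They are mixtures of ergodic elements of $\mathcal G$. The right derivative of the pressure in the direction of a local function $w$ is $\max_{\mathcal G}\mu(w)$.

Let $\Delta$ be the lattice Laplacian and $E(k)=2\sum_j(1-\cos k_j)$. Gaussian domination [F-S-S] states that, for the classical model on $\Lambda$ in any constant field and for $\sum f_x=0$,
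$$\log\big\langle e^{\sum f_x\sigma^1_x}\big\rangle\le(2\beta)^{-1}(f,(-\Delta)^{-1}f).\tag{2.1}$$
If $0\le f\le1$ has mean $\bar f$, splitting the Fourier sum at $|k|=\|f\|_1^{-1/d}$ gives
$$(f-\bar f,(-\Delta)^{-1}(f-\bar f))\le C\|f\|_1^{1+2/d}.\tag{2.2}$$

**Proposition 2.1.** *Let $\mu\in\mathcal G$ be ergodic, and $\mathbf m=\mu(\sigma_0)$.*

*a) One has $|\mathbf m|=m$.*

*b) For finite $T$, the variance of $\sum_T\sigma^1_x$ is at most $C|T|^{1+2/d}$.*

*c) If $m>0$, there is $\eta>0$, independent of $\mu$, such that*
$$\mu((\sigma_0^3)^2)+2m^{-2}(\mathbf m_1^2+\mathbf m_2^2)\ge\tfrac13+6\eta.$$

As in [K-P-V], write $\sigma_x=(r_x\cos\theta_x,r_x\sin\theta_x,\varepsilon_xu_x)$, with $u_x\in[0,1]$, $\varepsilon_x=\pm1$ and $r_x=(1-u_x^2)^{1/2}$. A priori $u_x,\varepsilon_x,\theta_x$ are independent and uniform. Given $u$, the signs form an Ising model with couplings $\beta u_xu_y$, and the angles an XY model with couplings $\beta r_xr_y$. Monotonicity in $u$ was exploited in [C-C]. The next lemma is in the spirit of [SH], and its entropy inequality is a continuous version of one in [G-R-S-T].

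**Lemma 2.2.** *If $\mu,\mu'\in\mathcal G$ are ergodic and $\mu(u_0^2)\le\mu'(u_0^2)$, then the field $u$ is stochastically smaller under $\mu$ than under $\mu'$.*

*Proof.* In a cube $B$, let $\Phi(u)=\log Z^{\rm Is}(u)+\log Z^{\rm XY}(r)$, with free boundary conditions. Under $\mu$ and $\mu'$, the density of $u|_B$ is $e^{\Phi+O(|\partial B|)}/\int e^\Phi$. So both laws maximize the sum of the entropy and the mean of $\Phi$, up to $O(|\partial B|)$.

Sample $u$ and $u'$ from these laws site by site, applying the conditional quantile functions to the same independent uniform variables $U_j$. Given $U_1,\dots,U_{j-1}$, the variables $u_j$, $u'_j$, $u_j\vee u'_j$, $u_j\wedge u'_j$ are increasing functions of $U_j$. The derivatives of the last two are, almost everywhere, those of the first two in some order. Now $\varphi(U_j)$ has entropy $\int\log\varphi'$, and conditioning lowers entropy. Hence the sum of the entropies of $u\vee u'$ and $u\wedge u'$ is at least that of $u$ and $u'$. It follows that
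$$\mathbb E[\Phi(u\vee u')+\Phi(u\wedge u')-\Phi(u)-\Phi(u')]\le C|\partial B|.\tag{2.3}$$

By Ginibre's inequality [GI], the mixed second derivatives of $\log Z^{\rm XY}$ in $r$ are nonnegative, so the XY part of the bracket is nonnegative. With $a=(u-u')_+$ and $b=(u'-u)_+$, the Ising part is
$$\int_0^1\!\!\int_0^1\sum_{x\ne y}a_xb_y\,(\partial_x\partial_y\log Z^{\rm Is})(u\wedge u'+ta+t'b)\,dt\,dt'.$$
All terms are nonnegative by Griffiths' inequalities.

For given $x\ne y$, choose neighbors $x',y'$ and disjoint paths from $x$ to $y$ and from $x'$ to $y'$. Suppose that these paths lie in $B$. Let $\zeta$ be the product of two independent copies of $\varepsilon$. Then
$$\operatorname{Cov}(\varepsilon_x\varepsilon_{x'},\varepsilon_y\varepsilon_{y'})=\tfrac12\mathbb E\big[(1-\zeta_x\zeta_{x'})(1-\zeta_y\zeta_{y'})\langle\varepsilon_x\varepsilon_{x'}\varepsilon_y\varepsilon_{y'}\rangle_\zeta\big],$$
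where $\langle\cdot\rangle_\zeta$ has couplings $\beta u_vu_w(1+\zeta_v\zeta_w)$. With probability bounded below, $\zeta=1$ on the first path and $\zeta=-1$ on the second. Griffiths' inequalities then give $\partial_x\partial_y\log Z^{\rm Is}\ge c(\min u_v)^{C}$. The minimum is over the two paths, and $c,C$ depend only on $x-y$.

Average the translates of the coupling and let $B$ grow. By (2.3), any limit is a translation invariant coupling with $a_xb_y=0$ for all $x,y$. Thus, almost surely, $u\le u'$ everywhere or $u\ge u'$ everywhere. The spatial average of $u'^2-u^2$ is a nonnegative constant, so $u=u'$ on the invariant event $\{u\ge u'\}$. □

**Lemma 2.3.** *For $\mu\in\mathcal G$, one has $\mu(\varepsilon_x\varepsilon_y\,|\,u)=\langle\varepsilon_x\varepsilon_y\rangle^+_u$, where $\langle\cdot\rangle_u^+$ is the Ising plus state.*

*Proof.* Define $\tilde\mu$ by keeping $(u,\theta)$ and resampling the signs from $\langle\cdot\rangle^+_u$. In a cube $B$, its density with respect to the free Gibbs measure is $e^{O(|\partial B|)}$. Hence $\tilde\mu\in\mathcal G$. Let $\chi(u)=u(1-u^2)$. Integration by parts in $u_0$ shows that
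$$\chi'(u_0)+\beta\chi(u_0)\sum_{y\sim0}\Big(u_y\varepsilon_0\varepsilon_y-\frac{u_0r_y}{r_0}\cos(\theta_0-\theta_y)\Big)$$
has mean zero under both measures. The term containing the signs therefore has the same mean under both.

Write $\langle\cdot\rangle=\mu(\cdot|u)$. Lebowitz' inequality [LE] reads
$$\langle\varepsilon_I\rangle^+-\langle\varepsilon_I\rangle\ge\big|\langle\varepsilon_J\rangle^+\langle\varepsilon_I\varepsilon_J\rangle-\langle\varepsilon_J\rangle\langle\varepsilon_I\varepsilon_J\rangle^+\big|.$$
Since the left side is nonnegative, the lemma holds for neighbors. The general case follows by induction along a path, taking for $J$ an edge. □

*End of the proof of Proposition 2.1.* By Lemma 2.3, $\mu(\sigma^3_0\sigma^3_x)$ is the mean of an increasing function of $u$. We apply Lemma 2.2 after rotations. For ergodic $\mu,\mu'$ and unit vectors $e,e'$, we get
$$\mu((\sigma_0\cdot e)^2)\le\mu'((\sigma_0\cdot e')^2)\ \Longrightarrow\ \mu((\sigma_0\cdot e)(\sigma_x\cdot e))\le\mu'((\sigma_0\cdot e')(\sigma_x\cdot e')).\tag{2.4}$$
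Averaging over $x$ then gives $|\mathbf m\cdot e|\le|\mathbf m'\cdot e'|$.

A quadratic form of trace one on $\mathbb R^3$ equals $1/3$ on the vectors of some orthonormal basis. So $\Gamma(x)=\mu(\sigma_0\cdot\sigma_x)$ and $|\mathbf m|$ do not depend on $\mu$. As $m=\max_{\mathcal G}\mu(\sigma^3_0)$, this proves a). We may compute $\Gamma$ in a limit of torus states. By (2.1), the Fourier transform of $\Gamma-m^2$ is at most $3/(\beta E(k))$, and b) follows as in (2.2).

The same argument shows that $\mu((\sigma_0\cdot e)^2)\le1/3$ implies $(\mathbf m\cdot e)^2\le m^2/3$. Fix $\mu'$ and $e'$ with $(\mathbf m'\cdot e')^2=m^2/2$. Then $\mu'((\sigma_0\cdot e')^2)=\frac13+6\eta$ with $\eta>0$. By (2.4), either $\mu((\sigma^3_0)^2)\ge\frac13+6\eta$ or $\mathbf m_3^2\le m^2/2$. This proves c). □

## 3. Coherent states and zeros of the partition function.

We say that a statement holds *near the classical point* if it holds as soon as $1/S$, $1/n$, $h$ and $|\beta'-\beta|$ are small enough.

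*A. Limit states.*

**Proposition 3.1.** *If these four quantities tend to zero along a sequence, there are a subsequence and $\mu\in\mathcal G$ such that $\langle P(\mathbf s)\rangle\to\mu(P(\sigma))$ for all local polynomials $P$.*

*Proof.* Let $\varrho$ be the density matrix and $|\sigma\rangle$ the product coherent states [LI]. Consider the probability measure $(2S+1)^{|\Lambda|}\langle\sigma|\varrho|\sigma\rangle d\sigma$. It gives $P$ the mean $\langle P(\mathbf s)\rangle+O(1/S)$. By concavity of $-t\log t$, its entropy is at least $-\operatorname{Tr}\varrho\log\varrho-|\Lambda|\log(2S+1)$. By (1.2) and upper semicontinuity of the specific entropy, every limit point is a maximizer in the classical variational principle. □

*B. Two consequences of the Lee–Yang theorem.*

Set $\Psi(F)=\log(\operatorname{Tr}e^{H+F}/\operatorname{Tr}e^H)$. This function is convex on self-adjoint operators, and $\Psi(F)\le\log\langle e^F\rangle$ by the Golden–Thompson inequality.

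Put $\ell=2S$, and realize each spin as the symmetric part of $\ell$ spins $1/2$, called *slots*. Up to an additive constant, $\mathbf s_x\cdot\mathbf s_y$ is $2\ell^{-2}$ times the sum of the transpositions of a slot of $x$ with a slot of $y$.

**Proposition 3.2.** *Let $B_f=\sum f_xs^1_x$, with $f$ real.*

*a) One has $\log\langle e^{B_f}\rangle\le\frac12\sum|f_x||f_y|\tau_{xy}$.*

*b) One has $\operatorname{Tr}e^{H+zB_f}\ne0$ for complex $z$ with $|z|\,\|f\|_\infty<h$.*

*Proof.* We follow [AS], [S-F]. To an invertible operator $G$ on the slots, associate the polynomial $\sum G_{ab}z^az'^b$, where $a,b$ are the sets of down spins. Asano contraction shows that the absence of zeros in the open unit polydisc is preserved under products of operators. It also shows that this property implies $\operatorname{Tr}(Ge^{\sum\zeta_xs^3_x})\ne0$ when all $\operatorname{Re}\zeta_x>0$.

The property holds for $e^{tP}$, where $P$ is a transposition and $t\ge0$. If $X,Z$ are Pauli matrices on one slot, it holds for $e^{tX}$ with $t$ real. By the triangle inequality, it holds for $e^{t(hZ+\zeta X)}$ with $|\zeta|<h$ and $t>0$ small. The symmetrizers are limits of products of operators $e^{t(P-1)}$. Trotter's formula and Hurwitz' theorem now give b).

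After exchanging the axes 1 and 3, they also show that, for $f\ge0$, the even function $\langle e^{zB_f}\rangle$ has only imaginary zeros. It is then a product $\prod(1+z^2/t_j^2)$, which gives a) for $f\ge0$, as in [NE]. Finally $\langle e^{B_f}\rangle\le\langle e^{B_{|f|}}\rangle$, because $e^H$ and $s^1_x$ have nonnegative entries. □

**Proposition 3.3.** *There is a constant $A_0$ with the following properties.*

*a) For each fixed $h$, one has $A\le A_0$ if $S$ is large enough and $nh\ge1$.*

*b) Fix $A'$ and $R$. Near the classical point, $A\le A'$ implies $\tau(T)\le A_0|T|^{1+2/d}$ for all $T$ of diameter at most $R$.*

*Proof.* a) Let $f_x=\cos k\cdot x$ or $\sin k\cdot x$, with $k\neq0$, and $\varphi(z)=|\Lambda|^{-1}\Psi(zB_f)$. This function is even and analytic for $|z|<h$, and $\operatorname{Re}\varphi\le h$. By the Borel–Carathéodory inequality, $\varphi(z)=\frac12\varphi''(0)z^2+O(z^4/h^3)$ for $|z|\le h/2$.

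Lieb's inequalities hold in finite volume and with nonconstant fields. For real $z$, $\varphi(z)$ is thus within $C/S$ of its classical analog, which is bounded by (2.1). Taking $z=S^{-1/4}$, we get, uniformly in $k$ and $n$,
$$\varphi''(0)\le\frac{\|f\|_2^2}{\beta'E(k)|\Lambda|}+O_h(S^{-1/2}).$$
The number $|\Lambda|\varphi''(0)$ is the Duhamel two point function of $B_f$. It differs from $\langle B_f^2\rangle$ by at most $\frac1{12}\|[B_f,[H,B_f]]\|\le C|\Lambda|/S^2$; see [D-L-S]. So $\hat\tau(k)\le(\beta'E(k))^{-1}+1$ for large $S$. By (4.2) below, $\hat\tau(0)\le2/h$. We conclude with (2.2), since $|T|^2n^{-d}\le n^{-2}|T|^{1+2/d}$.

b) Take a limit $\mu$ as in Proposition 3.1, along which $A\le A'$. The spatial average of $\sigma^1$ vanishes under $\mu$, so almost every ergodic component has $\mathbf m_1=0$. By Proposition 2.1 b), $\lim\tau(T)\le C|T|^{1+2/d}$. Up to translation there are finitely many sets $T$, so any $A_0>C$ will do. □

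## 4. Random cycles.

We recall the representation of [TO], [N1]. A *picture* consists of the following independent objects.

- Each edge carries a Poisson number of *links*, with mean $2\beta'$. A link has a uniform time in $[0,1]$, and each of its two *ends* occupies a uniform slot of the corresponding site.
- Each site carries a Poisson number of *pins*, with mean $2h$. A pin occupies a uniform slot. It also has a uniform time, used only for numbering.
- Each site $x$ carries a uniform permutation $\kappa_x$ of its slots.

Let $\pi$ be the product of the transpositions defined by the links, in chronological order, followed by the $\kappa_x$. A cycle of $\pi$ is *anchored* if it contains a pinned slot, and *free* otherwise. The same words apply to its slots. From now on, $\mathbb P$ is the law of the picture reweighted by $2^{\#\{\text{free cycles}\}}$.

Color the anchored cycles $+1$, and the free cycles by independent fair signs. Let $t_x(v)$ be the mean color at $x$ after the links of time at most $v$ have acted. The Poisson expansion of $e^H$ shows that $t(0)$ has the law of $s^3$, and that
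$$e^{\Psi(F(s^3))}=\mathbb E\exp\int_0^1F(t(v))\,dv.\tag{4.1}$$

The first slot of a site $x$ is its *probe*, and is also denoted by $x$. Let $g_x$ be the fraction of anchored slots at $x$. Let $\chi_{ij}=1$ if $j=\pi^a(i)$ for some $a\ge0$ with no pin on $i,\pi(i),\dots,\pi^a(i)$, and $\chi_{ij}=0$ otherwise. Set
$$\gamma_{xy}=\mathbb E\big[\chi_{xy}\,2^{-\mathbf 1\{x\text{ free}\}}\big].$$

**Proposition 4.1.** *a) For $x\ne y$,*
$$\tau_{xy}=e^{2h/\ell}(\gamma_{xy}+\gamma_{yx}),\qquad\text{and}\qquad\sum_z\tau_{xz}\le1+1/h.\tag{4.2}$$

*b) Under $\mathbb P$, the links and pins are stochastically dominated by Poisson processes of twice the original intensities.*

*c) Given $g$, the probes are anchored independently, with probabilities $g_x$. Moreover $\mathbb E[t_x(0)^2|g]\le\frac13+g_x+\frac1\ell$.*

*Proof.* a) Insert in the trace a lowering operator at a slot $i$ and a raising operator at $j\ne i$. A coloring contributes exactly when $i,j$ are on one cycle, the arc $[i,j)$ is down, and the rest of this cycle is up. The arc must carry no pin, and every other free cycle gives a factor 2. Requiring in addition that $j$ carry no pin multiplies the result by $w=e^{-2h/\ell}$. This gives the identity. An arc of length $a$ has weight $w^a$, so the sum over $j$ is at most $\sum_{a\ge1}w^a\le\ell/(2h)$. This gives the inequality.

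b) Adding a link or a pin multiplies the weight by at most 2. This implies the domination [G-K].

c) The law is invariant under relabeling the slots of each site, which gives the first claim. Take two free slots at $x$. Multiplying $\kappa_x$ by their transposition merges or splits their cycles and leaves the anchored cycles unchanged. Given the anchored slots, they are therefore on the same cycle with probability $1/3$. The second claim follows. □

## 5. First reductions.

Sections 6, 7 and 8 will establish the following statement.

**Proposition 5.1.** *Suppose $m>0$. There are $A_1\ge A_0$ and $L$ such that, for every $A'$, the following holds near the classical point: if $2L$ divides $n$, $nh\ge1$ and $A\le A'$, then $A\le A_1$.*

The neighborhood may depend on $A'$, but $A_1$ and $L$ do not.

*Proof of Theorem 1.3.* Take $A'=2A_1$, and let $h_0$ be a field allowed by Proposition 5.1. For large $S$ and $n\ge1/h_0$, Proposition 3.3 a) gives $A\le A_1$ at $h=h_0$. On $[1/n,h_0]$, the function $h\mapsto A$ is continuous and takes no value in $(A_1,2A_1]$. It therefore stays at most $A_1$. □

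*Proof of Theorem 1.1.* By (1.2) and convexity, $\limsup m_S(\beta')\le m$. We may then assume $m>0$. Given a sequence $S\to\infty$, $\beta'\to\beta$, choose $h\to0$ and then $n\to\infty$ so fast that $\langle s^3_0\rangle\le m_S(\beta')+o(1)$ and Theorem 1.3 applies. Let $\mu$ be a limit state.

Let $X_q$ be the mean spin in a cube $q$. In the cycle representation, $X_q^3$ is the mean of $g$ over $q$ plus the contribution of the free cycles. The first term is nonnegative, with expectation $\langle s_0^3\rangle$. By (4.2), two slots at $x\ne y$ lie on the same free cycle with probability at most $\tau_{xy}$. Hence
$$\langle|X^3_q|\rangle\le\langle s^3_0\rangle+|q|^{-1}(\tau(q)+|q|)^{1/2},\qquad\langle|X^1_q|\rangle=\langle|X^2_q|\rangle\le|q|^{-1}\tau(q)^{1/2}.$$
On the other hand $\mu(|X_q|)\ge m$, by Proposition 2.1 a) and Jensen's inequality in each ergodic component. Along the subsequence, we obtain $m\le\liminf m_S(\beta')+C|q|^{1/d-1/2}$. It remains to let $q$ grow. □

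## 6. Blocks without anchored probes.

Assume $m>0$, and partition $\Lambda$ into cubes of side $L$, called *blocks*.

**Proposition 6.1.** *Let $\lambda\ge1$, and let $L$ be large enough, depending only on $\lambda$. For every $A'$, the following holds near the classical point. If $A\le A'$, and if $T$ is a union of $k$ blocks with $\tau(T)\le4A_0L^{d+2}k$, then*
$$\mathbb P(T\text{ contains no anchored probe})\le2e^{(1-\eta\lambda)k}.$$

*Proof.* Set $v=6\lambda/m^2$ and choose $L_0$ with $v^2A_0L_0^{2-d}\le1/2$. For a block $Q$, let $Y^a_Q$ be the average of $(X^a_q)^2$ over all cubes $q\subset Q$ of side $L_0$. Put
$$W_Q=L^{-d}\sum_{x\in Q}(s^3_x)^2+2m^{-2}(Y^1_Q+Y^2_Q).$$
Sums over $Q$ run over the blocks of $T$.

*First step.* Consider the classical function $w=(\sigma^3_0)^2+2m^{-2}((X_q^1)^2+(X_q^2)^2)$. By Proposition 2.1 c) and Jensen's inequality, $\mu(w)\ge\frac13+6\eta$ on $\mathcal G$. So there is $t_0>0$ such that the perturbation $-t_0w$ lowers the classical pressure by at least $t_0(\frac13+5\eta)$.

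Removing the bonds which leave the blocks of $T$ changes $\Psi$ by at most $CkL^{d-1}$, and the traces then factorize. In one block, the normalized trace converges to the classical integral. For large $L$, and near the classical point, we get
$$\Psi\big(-t\textstyle\sum W_Q\big)\le-tk(\tfrac13+4\eta)\tag{6.1}$$
with $t=t_0L^d$. By convexity, (6.1) also holds with $t=3\lambda$, once $t_0L^d\ge3\lambda$.

*Second step.* Choose independently a uniform cube $q(Q)$ in each block. We use successively convexity, the Golden–Thompson inequality, the bounds $e^{vX^2}\le e^{vX}+e^{-vX}$ for $|X|\le1$, and Proposition 3.2 a). This gives
$$\Psi\Big(v\sum Y^1_Q\Big)\le k\log2+\frac{v^2}2\,\mathbb E_q\sum_{Q,Q'}\langle X^1_{q(Q)}X^1_{q(Q')}\rangle.$$
By Proposition 3.3 b), the diagonal terms add up to at most $kA_0L_0^{2-d}$. The others contribute at most $4L^{-2d}\tau(T)\le16A_0L^{2-d}k$. The right side is thus at most $k$ for large $L$. The same holds for $Y^2$.

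Let $F=-\lambda L^{-d}\sum_T(s^3_x)^2$. It is the mean of $-3\lambda\sum W_Q$, $v\sum Y_Q^1$ and $v\sum Y^2_Q$. Therefore
$$\Psi(F)\le-\lambda k(\tfrac13+4\eta)+k.$$

*Third step.* Each link at $x$ changes $t_x^2$ by at most $4/\ell$. By (4.1), the Cauchy–Schwarz inequality and Proposition 4.1 b),
$$\mathbb E\,e^{F(t(0))/2}\le\exp\big(\tfrac12\Psi(F)+C\lambda k/\ell\big).$$
By Proposition 4.1 c) and Jensen's inequality, the left side is at least
$$\mathbb P\Big(\sum_Tg_x\le\eta|T|\Big)\exp\Big(-\frac{\lambda k}2\Big(\frac13+\eta+\frac1\ell\Big)\Big).$$
This probability is therefore at most $e^{(1-\eta\lambda)k}$ for large $\ell$. When $\sum_Tg_x>\eta|T|$, the conditional probability that no probe is anchored is at most $e^{-\eta L^dk}\le e^{-\eta\lambda k}$. □

## 7. Wires and the Green function.

*A. A decomposition of the law of the picture.*

Fix an integer $M$. A *wire* consists of two sites $x,y$ with $0<|x-y|<2L$, a fixed shortest lattice path between them, and two integers $1\le a,b\le M$. Let $N=N(L,M)$ bound the number of wires through a site. Divide the wires into at most $2N$ classes, so that wires of one class have no common end site. Order the wires class by class.

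Fix $0<\alpha\le\min(1,\beta/N)$. By attaching independent labels, we split the links of each edge into Poisson families. There is one family of mean $\alpha$ for each wire using the edge, and the remaining links are *plain*. A wire is *dark* if it has no link, and *lit* if it has exactly one link on each of its edges.

The *items* of a site are its probe, its pins and its link ends. They are plain unless they belong to a wire. The plain items are numbered, the probe first and the others by their times. The *state* of a site $z$ records which items share a slot, and the permutation induced by $\kappa_z$ on the occupied slots by first return.

Sum out everything except the items and the states. The weight of a picture becomes the product of the Poisson weights, of one factor for each site, and of a factor 2 for each free cycle containing an item. For $k$ items on distinct slots, the site factor is
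$$w_k=\prod_{j<k}\Big(1-\frac j\ell\Big)\cdot\frac1{k!}\prod_{j=k}^{\ell-1}\frac{j+2}{j+1}.$$
The last product accounts for the cycles of $\kappa_z$ without items, as one sees by inserting the unoccupied slots one at a time. Thus $w_{k+1}/w_k=(1-k/\ell)/(k+2)$. For large $\ell$ and $k\le M+2N$, this ratio is at least $\rho=(2M+4N+4)^{-1}$.

Call a site $z$ *clean* if the following three conditions hold.

1. It has $k\le M$ plain items, all its items are on distinct slots, and each wire through $z$ is dark or lit.
2. Its permutation is obtained from one of the plain items by inserting the lit wires in order, by this rule. At an interior site of the path, the two link ends form a 2-cycle. At $x$, the link end is inserted immediately before the plain item number $a$, which must exist. The same is done at $y$ with $b$.
3. An independent coin with success probability $\rho^jw_k/w_{k+j}$ succeeds, where $j$ is the number of items which are not plain.

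A wire is *usable* if all its sites are clean and its items $a,b$ exist. Its bit $\xi$ is 1 if it is lit, and 0 if it is dark. Delete the links of all usable wires, and restrict the states by first return. The slots which are still occupied are called *ports*, and the reduced picture defines a permutation $\pi_0$ of the ports. Let $\mathcal F$ be generated by the reduced picture and the set of clean sites. From now on, $\pi$ is replaced by its first return map on the ports. This does not affect anchoring or $\chi$.

**Lemma 7.1.** *One has*
$$\pi=P_r^{\xi_r}\cdots P_1^{\xi_1}\pi_0,\tag{7.1}$$
*where the product is over the usable wires. Each $P_i$ is an $\mathcal F$-measurable transposition of two ports at the end sites of the wire. These ports are $a$ and $b$ if no other wire is lit at those sites.*

*Given $\mathcal F$, the bits have the law of independent Bernoulli variables with parameters in $[c,1/2]$, reweighted by $2^{\#\{\text{free cycles}\}}$. Here $c>0$ depends only on $L,M,\alpha$.*

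*Proof.* Insert a lit wire before two ports $a',b'$. An orbit about to reach $a'$ now meets the first link, follows the path through the 2-cycles, and arrives at $b'$. The same holds in the other direction. So the first return map is multiplied on the left by $(a'\,b')$, and no cycle avoiding the ports is created. Reinsert the usable lit wires in order, each before the first port which follows it in the actual permutation. This gives (7.1).

Changing the bit of a usable wire affects only clean sites. The weight of such a site, coin included, is $w_k\rho^j$. Lighting a wire with $p$ edges therefore multiplies the weight by $(\alpha\rho^2)^p$, apart from the free cycles. □

*B. Exposing the free cycles.*

This subsection adapts the determinant argument of [O1], [O2]; see also [D-L-M].

Fix $\mathcal F$. In (7.1), the image of a given port is found by reading at most one bit from each class, hence at most $2N$ bits. Let $\mathbf a$ be a family of disjoint cycles without pins, given together with the bits read along them. The occurrence of $\mathbf a$ fixes these bits and leaves the others independent under the Bernoulli law.

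On the ports outside $\mathbf a$, put $\Pi_{ij}=\mathbf 1\{\pi(i)=j\}$. Let $K$ be the conditional Bernoulli mean of $\Pi$, which is doubly stochastic. Let $\Pi'$ and $K'$ be the restrictions to the unpinned ports. Changing one bit is a perturbation of rank at most one, so all minors of $I-\Pi'$ are affine in each bit. Consequently
$$\det(I-K')\ \text{ and }\ \operatorname{adj}(I-K')\ \text{ are the means of }\ \det(I-\Pi')\ \text{ and }\ \operatorname{adj}(I-\Pi').\tag{7.2}$$

The matrix $\Pi'$ is a direct sum of cycles and nilpotent chains. So $\det(I-\Pi')$ is the indicator that there is no free cycle outside $\mathbf a$. Similarly, $\operatorname{adj}(I-\Pi')_{ij}$ is $\chi_{ij}$ times the indicator that there is none, except possibly the cycle of $i$.

When $\mathbf a$ consists of all the free cycles, $I-K'$ is therefore invertible. We then set $G=(I-K')^{-1}$, extended by zero. Call a free cycle *isolated* if $\det(I-K')=0$ when $\mathbf a$ consists of all the other free cycles.

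**Lemma 7.2.** *One has $\mathbb EG_{xy}\le\gamma_{xy}\le\mathbb EG_{xy}+\mathbb P(x,y\text{ are on the same isolated cycle})$.*

*Proof.* Let $p(\mathbf a)$ be the Bernoulli probability of $\mathbf a$. Given $\mathcal F$, the family of all free cycles has law $Z^{-1}2^{|\mathbf a|}p(\mathbf a)\det(I-K')$, where $Z$ is the normalization. The conditional mean of $\chi_{xy}2^{-\mathbf 1\{x\text{ free}\}}$ is
$$Z^{-1}\sum_{\mathbf a}2^{|\mathbf a|}p(\mathbf a)\operatorname{adj}(I-K')_{xy}.$$
The terms with nonzero determinant add up to $\mathbb E[G_{xy}|\mathcal F]$. The others come from isolated cycles. □

## 8. Proof of Proposition 5.1.

Assume $A\le A'$. Call a block *good* if

- (G1) it contains an anchored probe;
- (G2) each of its sites has at most $M$ items, on distinct slots, and all wires through its sites are dark.

Other blocks are *bad*. The sites of a good block are clean. Distances between blocks are measured in units of $L$, and a $*$-path has steps of length one.

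*A. Paths of bad blocks.*

We use a binary tree of scales, as in [R]. Since the correlations are controlled only on average, the branches have to be selected.

**Proposition 8.1.** *One can choose $L,M,\alpha$ and constants $C_p$, independent of $A'$, so that the following holds near the classical point. For all $p\ge1$ and $R\ge1$, the probability that a $*$-path of bad blocks leads from a given block to distance $R$ is at most $C_pR^{-p}$.*

*Proof.* Set $J_j=2^{9(j+1)}$, $r_0=1$ and $r_{j+1}=3J_jr_j$, so that $\log r_j=O(j^2)$. Let $\mathcal T_0(Q)=\{Q\}$. Let $\mathcal T_{j+1}(Q)$ consist of the disjoint unions $T\cup T'$ which lie within distance $r_{j+1}$ of $Q$, where $T,T'$ belong to families of level $j$ centered within that distance, and
$$\tau(T,T')\le A_0L^{d+2}/4.\tag{8.1}$$
A member of $\mathcal T_j(Q)$ has $2^j$ blocks. By induction and Proposition 3.3 b), it satisfies $\tau(T)\le A_0L^{d+2}(2^{j+1}-1)$. Also $|\mathcal T_{j+1}|\le((2r_{j+1}+1)^d|\mathcal T_j|)^2$, whence $|\mathcal T_j|\le\exp(C_d2^j)$.

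We claim that every $*$-path from $Q$ to distance $r_j$ contains a member of $\mathcal T_j(Q)$. Assume this for $j$, and take a path reaching distance $r_{j+1}$. It has blocks at the distances $3ir_j$, for $0\le i<J_j$. It therefore contains $J_j$ disjoint sets of level $j$. Let $U$ be their union, and suppose $\tau(U)\le A''|U|^{1+2/d}$. Then two of these sets satisfy
$$\tau(T,T')\le\frac{A''(J_j2^jL^d)^{1+2/d}}{J_j(J_j-1)}\le A''2^{-j}L^{d+2}/4.$$
If $2^j\ge A'/A_0$, we take $A''=A'$. For the finitely many other $j$, Proposition 3.3 b) allows $A''=A_0$. In both cases (8.1) holds, and the claim follows.

If the $k=2^j$ blocks of such a set are all bad, then half of them violate (G1) or half of them violate (G2). By Proposition 6.1, the first event has probability at most $2^{k+1}e^{(1-\eta\lambda)k/2}$. Choose $\lambda$ so that this is at most $e^{-(C_d+1)k}$, and then choose $L$.

Violation of (G2) is an increasing event in the links and pins, and depends on a bounded number of blocks. Under the dominating Poisson law, its probability is as small as we wish if we take $M$ large, then $\alpha$ small, then $\ell$ large. The second event then obeys the same bound.

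A bad path thus reaches distance $r_j$ with probability at most $2\exp(-2^j)$. As $\log r_{j+1}=O(j^2)$, the proposition follows. □

From now on, constants may depend on $L,M,\alpha$, but not on $A'$.

Let $\Omega$ be the event that all $*$-clusters of bad blocks have diameter at most $n/(10L)$. Its complement has probability $O(n^{-p})$ for all $p$. On $\Omega$, fill in the holes of each cluster, and call the maximal sets so obtained *hulls*. They are disjoint. The exterior $*$-boundary of a hull is connected by nearest neighbor steps [TI], and consists of good blocks outside all hulls. Every block outside the hulls is good and has a good nearest neighbor.

Let $R_Q$ be 2 plus the diameter of the hull containing $Q$. Set $R_Q=2$ if there is no such hull or if $\Omega$ fails. By Proposition 8.1 and a union bound, all moments of $R_Q$ are bounded.

*B. Local estimates.*

Fix $T\subset\Lambda$. Let $f$ be the indicator of its probes, and $\phi=Gf\ge0$. For an anchored port $j$, set $e_j^2=\sum_iK_{ij}(\phi_i-\phi_j)^2$, and set $e_j=0$ otherwise. Since $K$ is doubly stochastic and $\phi$ vanishes on the pins,
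$$\mathcal E:=\sum_{x\in T}\phi_x=\tfrac12\sum_je_j^2.$$

Work on $\Omega$. If $Q$ is outside the hulls, let $\psi(Q)$ be the value of $\phi$ at its first anchored probe. On a hull, let $\psi$ be the minimum of its values on the exterior boundary. Let $D_Q$ be the sum of the $e_j$ over the ports in blocks within distance $R_Q$ of $Q$.

**Lemma 8.2.** *On $\Omega$, the following hold.*

*a) For nearest neighbor blocks, $|\psi(Q)-\psi(Q')|\le C(D_Q+D_{Q'})$.*

*b) For every probe $x\in Q$, $\phi_x\le\psi(Q)+CD_Q$.*

*c) The ports of an isolated cycle all lie in one hull.*

*Proof.* As an image is determined by at most $2N$ bits, $K_{i,\pi(i)}\ge c$ for every anchored port $i$. Hence
$$|\phi_i-\phi_{\pi(i)}|\le Ce_{\pi(i)}.\tag{8.2}$$

Let $a,b$ be anchored ports in two neighboring good blocks. The wire between them is usable, and all wires through their sites are dark. Its bit is therefore read only along anchored cycles, and is not fixed by $\mathbf a$. Lighting it sends $\pi^{-1}(a)$ to $b$. So $K_{\pi^{-1}(a),b}\ge c$, and
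$$|\phi_a-\phi_b|\le C(e_a+e_b).\tag{8.3}$$
Two anchored ports of one block outside the hulls can be compared through a good neighbor. Summing (8.3) along the boundary of a hull proves a). We also get b) for blocks outside the hulls.

An orbit which enters a good block arrives on a slot carrying no other link, so its next port is at the same site. Thus a cycle cannot leave a hull without having a port in the exterior boundary. Follow the cycle of an anchored probe of a hull until it reaches either a pin, where $\phi=0$, or this boundary. Then (8.2) and (8.3) give b). For a free probe, $\phi_x=0$.

Finally, a free cycle which is not contained in one hull has a port outside all hulls. Light the wire from this port to an anchored probe in a good neighbor. This anchors the cycle and does not affect the other free cycles. By (7.2), the cycle is not isolated. □

*End of the proof of Proposition 5.1.* Let $F(Q)=|T\cap Q|$, with mean $\bar F=L^d|T|/n^d$. By (2.2) on the torus of blocks, $F-\bar F$ is the divergence of a deterministic flow whose squared $\ell^2$ norm is at most $C|T|^{1+2/d}$. Lemma 8.2 and summation by parts give, on $\Omega$,
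$$\mathcal E\le\sum_Q\vartheta_QD_Q+\bar F\sum_Q\psi(Q),$$
where $\vartheta\ge0$ is deterministic and $\|\vartheta\|_2^2\le C|T|^{1+2/d}$.

Let $\nu_Q$ be the number of ports in $Q$. Its moments are bounded, by Proposition 4.1 b). Set $\Theta_{Q'}=\sum_Q\vartheta_Q\mathbf 1\{R_Q\ge|Q-Q'|\}$. The first sum is at most $(2\mathcal E\sum\nu_Q\Theta_Q^2)^{1/2}$, so
$$\mathcal E\le2\sum_Q\nu_Q\Theta_Q^2+2\bar F\sum_Q\psi(Q).\tag{8.4}$$
The inequalities of Cauchy–Schwarz, Minkowski and Young give
$$\mathbb E\sum_Q\nu_Q\Theta_Q^2\le C\|\vartheta\|_2^2\Big(\sum_{v\in\mathbb Z^d}\mathbb P(R_Q\ge|v|)^{1/4}\Big)^2\le C|T|^{1+2/d}.$$

A hull has at most $n$ times as many blocks as its boundary, and a block borders at most $3^d$ hulls. So $\sum\psi(Q)\le Cn\sum_x\phi_x$. By Lemma 7.2 and (4.2), $\mathbb E\sum_x\phi_x\le C|T|/h$. Since $nh\ge1$, the last term of (8.4) has mean at most
$$C|T|^2n^{1-d}/h\le C|T|^{1+2/d}.$$

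Outside $\Omega$, we follow each anchored cycle to a pin and use (8.2). This gives $\mathcal E\le Cn^{2d}\sum\nu_Q$, whose contribution to the mean is bounded. We have shown that
$$\sum_{x,y\in T}\mathbb EG_{xy}=\mathbb E\,\mathcal E\le C|T|^{1+2/d}.$$

By Lemma 8.2 c),
$$\sum_y\mathbb P(x,y\text{ are on the same isolated cycle})\le C\,\mathbb ER_Q^d+n^d\,\mathbb P(\Omega^c)\le C.$$
Lemma 7.2 and (4.2) now give $\tau(T)\le A_1|T|^{1+2/d}$, with $A_1$ independent of $A'$. □
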